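\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.78]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}
\allowdisplaybreaks

\begin{document}

\title{\bf Uniqueness of extremals and sharp stability for the fractional $L^p$ Sobolev and Hardy--Sobolev inequalities with $1<p\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
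\maketitle

\begin{abstract}
In this paper, we study the inequality
\[
\Big(\iint_{\R^n\times\R^n}\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy\Big)^{\frac1p}\ge S\Big(\int_{\R^n}\frac{|u|^q}{|x|^\beta}\,dx\Big)^{\frac1q},\qquad q=\frac{p(n-\beta)}{n-sp},
\]
for all $n\ge1$, $0<s<1$, $1<p\le2$ and $0\le\beta<sp<n$. When $p\neq2$, no formula for the extremal functions is known, even for $\beta=0$.

In the first part, we prove that the extremal function is unique up to the symmetries of the inequality, and that it is nondegenerate.

In the second part, we obtain stability estimates with optimal exponents, both for the inequality and for its Euler--Lagrange equation.

The main tool is an oscillation theorem for nonlocal operators whose kernels satisfy a four-point inequality. It takes the place of the harmonic extension used when $p=2$.
\end{abstract}

\tableofcontents

\section{Introduction}

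\subsection{Overview of this paper}
This paper concerns the fractional version of the $L^p$ Caffarelli--Kohn--Nirenberg inequality with no weight on the derivative term. The results fall into two groups. The first describes the extremal functions, and the second gives quantitative stability.

Subsection \ref{s12} recalls the first-order theory that motivates the problem. Subsection \ref{s13} surveys the fractional case and states the theorems. Subsection \ref{s14} explains the method and its sources.

\subsection{About the first-order inequality}\label{s12}
Consider the inequality $\||x|^{-a}\nabla u\|_{L^p}\ge S\||x|^{-b}u\|_{L^q}$ of \cite{CKN}. For $a=b=0$, Br\'ezis and Lieb \cite{BL} asked whether the deficit controls the distance to the extremal functions. This was proved by Bianchi and Egnell \cite{BE} for $p=2$, and by Figalli and Zhang \cite{FZ} for $1<p<n$, with the optimal exponent $\max\{2,p\}$.

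Weights were added by Deng and Tian \cite{DT} and by Zhou and Zou \cite{ZZ}, whose paper is the starting point of this one. That paper also considered the stability of critical points for $p\ne2$; the sharp unweighted estimate is due to Liu and Zhang \cite{LZ}. More recently, the optimal dimensional order of stability constants was found in \cite{DEFFL,LW,ZZ2}, and the symmetry range for general $p$ in \cite{FLZ}. All these stability results start from an explicit formula for the extremal functions.

\subsection{About the fractional inequality}\label{s13}
We assume throughout that
\begin{equation}\label{par}
n\ge1,\quad 0<s<1,\quad 1<p\le2,\quad 0\le\beta<\sigma:=sp<n,\quad q=\frac{p(n-\beta)}{n-\sigma}.
\end{equation}
Write $\delta u(x,y)=u(x)-u(y)$, $dm=|x-y|^{-n-\sigma}dx\,dy$ and $d\nu=|x|^{-\beta}dx$. Set
\[
[u]^p=\iint|\delta u|^p\,dm,\qquad \|u\|^q=\int|u|^q\,d\nu,\qquad D=\big\{u\in L^{\frac{np}{n-\sigma}}(\R^n):[u]<\infty\big\}.
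\]
The inequality under study, with its sharp constant $S$, is
\begin{equation}\label{ineq}
[u]\ge S\|u\|,\qquad u\in D.
\end{equation}
Its Euler--Lagrange equation is $H(u)=0$, where
\begin{equation}\label{el}
H(u)\psi:=\iint|\delta u|^{p-2}\delta u\,\delta\psi\,dm-\int|u|^{q-2}u\psi\,d\nu,\qquad\psi\in D.
\end{equation}
Both are invariant under the dilations $u\mapsto\lambda^{(n-\sigma)/p}u(\lambda\,\cdot)$ and, if $\beta=0$, under translations. Let $\mathcal G$ be the group generated by these maps. Let $\M$ be the set of functions that give equality in \eqref{ineq}.

For $p=2$ and $\beta=0$, Lieb \cite{Lieb} computed $\M$. Nondegeneracy and stability were proved in \cite{DDS} and \cite{CFW}. For $p=2$ and $\beta>0$, uniqueness and nondegeneracy are due to Musina and Nazarov \cite{MN}; see also \cite{ADG}, and \cite{DGK} for stability.

Much less is known for $p\ne2$. Extremal functions exist, and up to sign and translation they are radially nonincreasing \cite{FS,BMS,MM}. Brasco, Mosconi and Squassina \cite{BMS} found their decay rate for $\beta=0$ and raised the problem of identifying them. Marano and Mosconi \cite{MM} found the decay rate for $\beta>0$. A global compactness theorem was obtained recently in \cite{BCM}. To our knowledge, uniqueness, nondegeneracy and quantitative stability have remained open for $1<p\ne2$. We prove them for $1<p<2$.

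\begin{theorem}\label{thm1}
Assume \eqref{par}. There is a positive, bounded, radially strictly decreasing solution $U$ of $H(U)=0$ such that
\[
\M=\{c\,TU:\ c\in\R,\ T\in\mathcal G\}.
\]
\end{theorem}

The second result concerns the linearized equation. Define
\begin{equation}\label{forms}
\begin{gathered}
\E(\phi,\psi)=\iint|\delta U|^{p-2}\delta\phi\,\delta\psi\,dm,\qquad
\langle\phi,\psi\rangle=\int V\phi\psi\,dx,\quad V=U^{q-2}|x|^{-\beta},\\
Q=\E-\Lambda\langle\cdot,\cdot\rangle,\quad\Lambda=\frac{q-1}{p-1},\qquad
\W=\{\phi\in D:\E(\phi,\phi)<\infty\}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm2}
Assume \eqref{par}. If $\beta>0$, the kernel $\NN$ of $Q$ in $\W$ is spanned by $Z=\frac{n-\sigma}pU+x\cdot\nabla U$. If $\beta=0$, it is spanned by $Z,\partial_1U,\dots,\partial_nU$.
\end{theorem}

The last two results give stability in the functional setting and in the critical point setting.

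\begin{theorem}\label{thm3}
Assume \eqref{par}. There is $K=K(n,s,p,\beta)>0$ such that
\[
\frac{[u]}{\|u\|}-S\ge K\inf_{v\in\M}\Big(\frac{[u-v]}{[u]}\Big)^2\qquad\text{for all }u\in D\setminus\{0\}.
\]
The exponent $2$ is optimal.
\end{theorem}

\begin{theorem}\label{thm4}
Assume \eqref{par}. There are $\eps_0,C>0$ such that, whenever $\inf_{T\in\mathcal G}[u-TU]\le\eps_0$,
\[
\inf_{T\in\mathcal G}[u-TU]\le C\|H(u)\|_{D^*}.
\]
The linear rate is optimal.
\end{theorem}

\begin{remark}
We prove uniqueness in a larger class than $\M$, namely among the ground states of Definition \ref{gs}. We do not classify all positive solutions, and the constants above come from compactness arguments. The restriction $p\le2$ is essential to the method, and the case $p>2$ is not settled here.
\end{remark}

\subsection{About the method}\label{s14}
The general scheme is that of Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS}. A bound on sign changes gives nondegeneracy, and continuation in a parameter gives uniqueness. Their bound comes from the harmonic extension, and we know of no such extension for $\E$.

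Instead, we observe that for $p\le2$ the radial kernel $\kappa$ of $\E$ satisfies
\begin{equation}\label{four}
\kappa_{13}\kappa_{24}<\min\{\kappa_{12}\kappa_{34},\ \kappa_{14}\kappa_{23}\},\qquad\kappa_{ij}=\kappa(r_i,r_j),\quad r_1<r_2<r_3<r_4.
\end{equation}
The only property of $U$ needed for this is monotonicity. We show that \eqref{four} forces second radial eigenfunctions to change sign at most twice. We then deform $(p,\beta)$ to $(2,0)$, keeping $\sigma$ fixed. No regularity theory for the fractional $p$-Laplacian is used.

Condition \eqref{four} is a multiplicative form of Kalmanson's condition \cite{Kal}. It also expresses the positivity of the $2\times2$ circular minors of \cite{CIM}. One step of Lemma \ref{matrix} is an infinitesimal form of Sallee's stretching of closed curves \cite{Sal}. The passage from nondegeneracy to stability follows the strategy of \cite{BE,FZ}, with Lemma \ref{embed} replacing the weighted embeddings of \cite{FZ}.

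\medskip\noindent\textbf{Organization of this paper.}
Section \ref{s2} contains the estimates for ground states. Section \ref{s3} proves the oscillation theorem and Theorem \ref{thm2}. Section \ref{s4} proves Theorems \ref{thm1}, \ref{thm3} and \ref{thm4}.

\medskip\noindent\textbf{Notations.}
We fix $n$ and $\sigma$, and let $z=(p,\beta)$ vary in the connected set
\[
\PP=\{(p,\beta):\ \max\{1,\sigma\}<p\le2,\ 0\le\beta<\sigma\}.
\]
Along a sequence $z_j$, quantities with index $j$ are formed with the parameters $z_j$. In Section \ref{s2}, the constants $c,C$ are locally uniform on $\PP$. We write $\E(\phi)=\E(\phi,\phi)$, and similarly for $Q$. The subscript $\rad$ denotes radial functions, and $a\wedge b=\min\{a,b\}$.

\section{Ground states}\label{s2}
This section introduces a class of solutions that is closed under limits of the parameters, and studies $\E$ on this class. We use the following known facts.

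\begin{itemize}
\item[(F1)] $C_c^\infty(\R^n)$ is dense in $D$ \cite{BGV}.
\item[(F2)] The symmetric decreasing rearrangement satisfies $[\,|u|^*]\le[u]$. Equality holds only if $u$ is a multiple of a translate of $|u|^*$ \cite[Theorem A.1]{FS}. Also $\||u|^*\|\ge\|u\|$, and for $\beta>0$ equality forces $|u|=|u|^*$. Rearrangement does not increase $L^r(dx)$ distances \cite[Theorems 3.4 and 3.5]{LL}.
\item[(F3)] For $v>0$ and $\zeta\ge0$, one has $|\delta v|^{p-2}\delta v\,\delta(\zeta^pv^{1-p})\le|\delta\zeta|^p$ \cite{BF}.
\item[(F4)] For $z=(2,0)$, the positive solutions of $H(u)=0$ in $D$ form one $\mathcal G$-orbit \cite{CLO,Li}.
\end{itemize}

The constant $S$ is bounded below uniformly on $\PP$. Indeed, $|\delta(|u|^{p/2})|^2\le|\delta u|^p$ reduces \eqref{ineq} to $p=2$. That case follows from the Sobolev and Hardy inequalities by H\"older's inequality.

\subsection{A priori estimates}
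Let $k(r,\rho)$ be the mean of $|re_1-\rho\omega|^{-n-\sigma}$ over $\omega\in\mathbb S^{n-1}$. It is symmetric, and for $r<\rho$ the classical expansion reads
\[
k(r,\rho)=\rho^{-n-\sigma}F(r^2/\rho^2),\qquad F={}_2F_1\big(\tfrac{n+\sigma}2,1+\tfrac\sigma2;\tfrac n2;\cdot\big).
\]
All Taylor coefficients of $F$ are positive. Hence $t\mapsto\log F(e^t)$ has positive first and second derivatives, and
\begin{equation}\label{ker}
\partial_rk>0,\qquad\partial_\rho k<0,\qquad\partial_r\partial_\rho\log k<0\qquad(0<r<\rho).
\end{equation}

A \emph{profile} is a nonzero, nonnegative, radially nonincreasing $U\in D$ with $H(U)=0$. We write $M=[U]^p=\|U\|^q$.

\begin{lemma}\label{strict}
Every profile is strictly decreasing, and hence positive.
\end{lemma}
\begin{proof}
Suppose that $U=a$ on an annulus. There the equation holds pointwise:
\[
2\int|a-U(y)|^{p-2}(a-U(y))\,k(|x|,|y|)\,dy=a^{q-1}|x|^{-\beta}.
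\]
By \eqref{ker}, the left side is strictly increasing in $|x|$. The right side is nonincreasing, a contradiction.
\end{proof}

Thus $\delta U\ne0$ almost everywhere, and we use the notation \eqref{forms} for any profile. For radial $\phi$,
\[
\E(\phi)=\iint\kappa(|x|,|y|)|\delta\phi|^2dx\,dy,\qquad\kappa(r,\rho)=|U(r)-U(\rho)|^{p-2}k(r,\rho).
\]
Since $p\le2$, the kernel $\kappa(r,\rho)$ strictly decreases when either variable moves away from the other. Set
\[
\A(w)=\iint(|\delta U|+|\delta w|)^{p-2}|\delta w|^2dm.
\]
H\"older's inequality gives
\begin{equation}\label{hold}
[w]^2\le\A(w)([U]+[w])^{2-p},\qquad[\phi]^2\le\E(\phi)[U]^{2-p}.
\end{equation}
So $(\W,\E)$ is a Hilbert space, and $\E(U,\psi)=\langle U,\psi\rangle$ on $\W$. It contains
\[
\W_0=\{\eta(U):\ \eta\text{ Lipschitz},\ \eta(0)=0\}.
\]

For $r>1$, let $R_r(a,b)=|a+b|^r-|a|^r-r|a|^{r-2}ab$. Both $R_r(a,b)$ and $(|a+b|^{r-2}(a+b)-|a|^{r-2}a)b$ are comparable to $(|a|+|b|)^{r-2}b^2$. By the equation,
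\begin{equation}\label{exp}
\begin{aligned}
[U+w]^p&=M+p\langle U,w\rangle+\iint R_p(\delta U,\delta w)\,dm,\\
\|U+w\|^q&=M+q\langle U,w\rangle+\int R_q(U,w)\,d\nu.
\end{aligned}
\end{equation}
If $\phi\in\W$, $\langle\phi,\phi\rangle<\infty$ and $\langle\phi,U\rangle=0$, dominated convergence gives
\begin{equation}\label{second}
[U+\eps\phi]^p-M^{1-p/q}\|U+\eps\phi\|^p=\tfrac{p(p-1)}2\eps^2Q(\phi)+o(\eps^2).
\end{equation}

\begin{definition}\label{gs}
A \emph{ground state} is a profile such that $Q(\phi)\ge0$ for all $\phi\in\W_0$ with $\langle\phi,U\rangle=0$. It is \emph{normalized} if $\int U^q\log U\,d\nu=0$.
\end{definition}

By (F2) and \eqref{second}, every nonzero element of $\M$ has the form $c\,TU$, where $T\in\mathcal G$ and $U$ is a ground state.

\begin{lemma}\label{apriori}
Every ground state has exactly one normalized dilate. Normalized ground states satisfy
\begin{equation}\label{bounds}
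c\le M\le C,\qquad\int U^{q-1}d\nu\le C,\qquad U(x)\le C(1+|x|)^{-\frac{n-\beta}{q-1}}.
\end{equation}
\end{lemma}
\begin{proof}
Inequality \eqref{ineq} gives $M\ge c$. Take $0\le\zeta\in C_c^\infty$ with $\zeta=1$ on $B_1$. Test the equation with $\zeta(\cdot/r)^p(U+\eps)^{1-p}$, use (F3), and let $\eps\to0$. This gives $U(r)^{q-p}r^{n-\beta}\le Cr^{n-\sigma}$, and therefore
\begin{equation}\label{weak}
t^q\nu(U\ge t)\le C\qquad(t>0).
\end{equation}

Let $g$ be a bounded truncation of $\log U$, minus its mean for the probability measure $U^qd\nu/M$. Then $Ug,Ug^2\in\W_0$, and
\[
|\delta(Ug)|^2-\delta U\,\delta(Ug^2)=U(x)U(y)|\delta g|^2\le|\delta U|^2.
\]
Hence $Q(Ug)\ge0$ implies $(\Lambda-1)\int g^2U^qd\nu\le M$. So $\log U$ has variance at most $(\Lambda-1)^{-1}$. Dilations shift its mean, which proves the first assertion. For normalized $U$, Chebyshev's inequality gives
\begin{equation}\label{cheb}
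\int_{|\log U|>T}U^qd\nu\le CMT^{-2}.
\end{equation}
Together with \eqref{weak}, this yields $M\le C$.

Next we use the Br\'ezis--Kato argument. Fix $\theta>0$, and let $\tau(t)$ be $t$ truncated to $[1/L,L]$. Put $h(t)=t\tau(t)^{\theta-1}$, $G(t)=\int_0^th'^{1/p}$ and $w=U\tau(U)^{(\theta-1)/p}$. Then $G(U)\ge c_\theta w$ and $|\delta G(U)|^p\le|\delta U|^{p-2}\delta U\,\delta h(U)$. Testing with $h(U)$ and using \eqref{cheb}, we get
\[
\|w\|^p\le C_\theta\int U^{q-p}w^pd\nu\le C_\theta T^{-2(1-p/q)}\|w\|^p+C_{\theta,T}.
\]
Choose $T$ large and let $L\to\infty$. Then $\int U^{q(p+\theta-1)/p}d\nu\le C_\theta$. The choice $\theta=1-p/q$ bounds $\int U^{q-1}d\nu$.

Large $\theta$ gives $\int_{U>a}U^qd\nu\le C\nu(U>a)^\vartheta$ for any fixed $\vartheta<1$. Testing with $(U-a)_+$, we obtain
\[
(b-a)^q\nu(U>b)\le C\nu(U>a)^{\vartheta\Lambda}\qquad(b>a\ge1).
\]
Take $\vartheta\Lambda>1$. Stampacchia's iteration gives $U\le C$. Finally, $U(r)^{q-1}\nu(B_r)\le C$ gives the decay.
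\end{proof}

\begin{lemma}\label{compact}
Let $U_j$ be normalized ground states for $z_j\to z\in\PP$. Then a subsequence converges almost everywhere to a normalized ground state for $z$.
\end{lemma}
\begin{proof}
Helly's theorem gives a limit $U$, and $U\in D$ by Fatou's lemma. By \eqref{bounds}, the functions $U_j^{q_j}(1+|\log U_j|)|x|^{-\beta_j}$ have a common integrable majorant. Hence $M_j\to\|U\|^q>0$, and the normalization passes to the limit.

By H\"older's inequality and Vitali's theorem, the equation passes to the limit for test functions in $C_c^\infty$. So $U$ is a profile and $[U_j]^{p_j}\to[U]^p$. By Scheff\'e's lemma, $|\delta U_j|^{p_j}\to|\delta U|^p$ in $L^1(m)$.

Let $\eta(U)\in\W_0$ be orthogonal to $U$. There are $c_j\to0$ such that $\phi_j=\eta(U_j)-c_jU_j$ is orthogonal to $U_j$. The quotients $\delta\phi_j/\delta U_j$ and $\phi_j/U_j$ are bounded and converge almost everywhere. Therefore $Q(\eta(U))=\lim Q_j(\phi_j)\ge0$.
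\end{proof}

\subsection{Weighted embeddings and linearization}
From now on, $U$ is a normalized ground state. Put $d\mu=U^qd\nu$ and $\gamma=1+q/p$, so that $2<\gamma<2q/p$.

\begin{lemma}\label{embed}
For $w\in D$ and $g=(|w|/U)\wedge2$,
\begin{equation}\label{emb1}
\|g\|_{L^\gamma(\mu)}^2\le C\A(w),\qquad\int_{|w|>2U}|w|^qd\nu\le C\A(w)^{q/p}.
\end{equation}
Moreover, $\|\phi/U\|_{L^\gamma(\mu)}^2\le C\E(\phi)$ on $\W$, and $\W$ embeds compactly in $L^2(V)$.
\end{lemma}
\begin{proof}
The set $\Omega=\{U\le t\}$ is $\R^n$ or the complement of a ball, so $|B_\rho(x)\cap\Omega|\ge|B_\rho|/2$ for $x\in\Omega$. Let $f\in D$ with $0\le f\le t$. Put $2^*=2n/(n-\sigma)$ and $G(x)^2=\int_\Omega|\delta f|^2|x-y|^{-n-\sigma}dy$. We follow Br\'ezis's proof of the fractional Sobolev inequality. Averaging over $B_\rho(x)\cap\Omega$ gives
\[
f(x)\le C\rho^{\sigma/2}G(x)+C\rho^{-(n-\sigma)/2}\|f\|_{L^{2^*}(\Omega)}.
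\]
Optimizing in $\rho$ and integrating, we get $\|f\|_{L^{2^*}(\Omega)}^2\le C\int_\Omega G^2$. On $\Omega\times\Omega$ we have $|\delta U|+|\delta f|\le2t$. Also $\nu(E)^{p/q}\le C|E|^{2/2^*}$ for every measurable $E$. Thus
\begin{equation}\label{cap}
\lambda^2t^{p-2}\,\nu(U\le t,\ f\ge\lambda)^{p/q}\le C\A(f)\qquad(\lambda>0).
\end{equation}

Let $t$ run over $2^{\mathbb Z}$, and put $E_t=\{t/2<U\le t\}$. With $f=|w|\wedge t$, inequality \eqref{cap} gives $\mu(E_t\cap\{g>\lambda\})\le C(\A(w)/\lambda^2)^{q/p}$. Integrating in $\lambda$ yields
\[
\int_{E_t}g^\gamma d\mu\le C\A(w)^{\gamma/2}\mu(E_t)^{1-\frac{\gamma p}{2q}}.
\]
By \eqref{bounds}, $\mu(E_t)\le Ct$, and $E_t$ is empty for $t>C$. Summing over $t$ proves the first estimate.

Now take $f_t=(|w|-t/2)_+\wedge(t/2)$. Then $\sum_t|\delta f_t|\le|\delta w|$. Since $b\mapsto(a+b)^{p-2}b$ is increasing, $\sum_t\A(f_t)\le\A(w)$. By \eqref{cap},
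\[
\int_{|w|>2U}|w|^qd\nu\le\sum_t(2t)^q\nu(U\le t\le|w|)\le C\sum_t\A(f_t)^{q/p}\le C\A(w)^{q/p}.
\]

The estimate on $\W$ follows by taking $w=\eps\phi$ and letting $\eps\to0$. By \eqref{hold} and local compactness, a bounded sequence in $\W$ has a subsequence that converges almost everywhere. Since $\gamma>2$ and $\mu$ is finite, it converges in $L^2(V)$.
\end{proof}

The next lemma is used in the proofs of all four theorems.

\begin{lemma}\label{lin}
Let $U_j\to U$ be as in Lemma \ref{compact}. Let $u_j=U_j+w_j$, with $w_j\neq0$, $\|w_j\|\to0$ and $\limsup[u_j]^{p_j}\le M$. Then $\eps_j:=\A_j(w_j)^{1/2}\to0$ and $[w_j]\le C\eps_j$. Along a subsequence, $\phi_j=w_j/\eps_j$ converges almost everywhere to some $\phi\in\W$. Suppose in addition that one of the following holds:
\begin{itemize}
\item[$(a)$] $\|u_j\|^{q_j}=M_j$ and $[u_j]^{p_j}\le M_j+o(\eps_j^2)$;
\item[$(b)$] $\|H_j(u_j)\|_{D_j^*}=o(\eps_j)$.
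\end{itemize}
Then $\phi\ne0$, $\langle\phi,U\rangle=0$ and $Q(\phi)\le0$.
\end{lemma}
\begin{proof}
The first identity in \eqref{exp} gives $\eps_j\to0$, and \eqref{hold} gives $[w_j]\le C\eps_j$. So $\phi_j$ is locally bounded in $W^{\sigma/4,1}$, and a subsequence converges almost everywhere. Fatou's lemma gives $\phi\in\W$. Put $\ell_j=\langle U_j,w_j\rangle_j$. By H\"older's inequality, \eqref{bounds} and Vitali's theorem, $\ell_j/\eps_j\to\langle U,\phi\rangle$.

With $g_j=(|w_j|/U_j)\wedge2$, we have
\[
(U_j+|w_j|)^{q_j-2}\phi_j^2\le C(g_j/\eps_j)^2U_j^{q_j}+C\eps_j^{-2}|w_j|^{q_j}1_{\{|w_j|>2U_j\}}.
\]
Multiply by $|x|^{-\beta_j}$. By \eqref{emb1} and \eqref{bounds}, the first term is equi-integrable and tight, and the second tends to zero in $L^1$. Hence
\begin{equation}\label{lim1}
\eps_j^{-2}\int R_{q_j}(U_j,w_j)\,d\nu_j\to\tfrac{q(q-1)}2\langle\phi,\phi\rangle.
\end{equation}
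By the definition of $\eps_j$ and Fatou's lemma,
\begin{equation}\label{lim2}
\liminf\eps_j^{-2}\iint R_{p_j}(\delta U_j,\delta w_j)\,dm\ge\max\big\{c,\tfrac{p(p-1)}2\E(\phi)\big\}.
\end{equation}

In case $(a)$, \eqref{exp} gives $\ell_j=O(\eps_j^2)$ and $\iint R_{p_j}\le\frac{p_j}{q_j}\int R_{q_j}+o(\eps_j^2)$. The conclusions follow from \eqref{lim1} and \eqref{lim2}.

In case $(b)$, \eqref{exp} gives $o(\eps_j)=H_j(u_j)u_j=(p_j-q_j)\ell_j+O(\eps_j^2)$, so $\langle U,\phi\rangle=0$. Also $(H_j(u_j)-H_j(U_j))w_j=o(\eps_j^2)$. Treating its two integrals as in \eqref{lim1} and \eqref{lim2}, we obtain $\max\{c,(p-1)\E(\phi)\}\le(q-1)\langle\phi,\phi\rangle$.
\end{proof}

\subsection{A density result}
Definition \ref{gs} involves only $\W_0$. We now show that this loses no information on radial functions.

\begin{lemma}\label{lattice}
$(i)$ Every $0\le\phi\in\W$ is the limit in $\W$ of the bounded, compactly supported functions $(\phi\wedge jU-1/j)_+$.

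$(ii)$ If $t>0$ and $0\le\psi\in\W$, then $\E(U\wedge t,\psi)\ge0$.
\end{lemma}
\begin{proof}
For $a>0$ and $h=\phi-aU$, we have $\E(\phi\wedge aU,h_+)=a\E(U,h_+)-\E(h_-,h_+)\ge0$. Hence $\E(\phi\wedge aU)\le\E(\phi)$. The functions in $(i)$ converge pointwise to $\phi$ and have energy at most $\E(\phi)$, so they converge in $\W$.

For $(ii)$, let $h$ be the unique minimizer of $\E$ under the constraint $h\ge U\wedge t$. Replacing $h$ by $h\wedge U\wedge t=U\wedge t$ does not increase $\E$. So $h=U\wedge t$, and $(ii)$ is its variational inequality.
\end{proof}

\begin{lemma}\label{dense}
$\W_0$ is dense in $\W_\rad$. In particular, $Q(\phi)\ge0$ for all $\phi\in\W_\rad$ with $\langle\phi,U\rangle=0$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $0\le\psi\in\W_\rad$ be bounded with compact support, viewed as a function of $v=|B_r|$. Let $\hat\psi$ be the derivative of the least concave majorant of $\int_0^v\psi$. Then $\hat\psi$ is nonincreasing, and it equals $\psi$ outside a union of disjoint intervals $I$. On each $I$, the function $\hat\psi$ is constant, while the primitive of $\psi-\hat\psi$ is nonpositive and vanishes at both ends.

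We claim that $\E(\hat\psi)\le\E(\psi)$. Let $\E_L$ be the form with kernel $\kappa\wedge L$ on $(0,L)^2$, where $L$ is large. By the monotonicity of $\kappa$, the function
\[
h(v)=\int_0^L(\hat\psi(v)-\hat\psi(v'))\,(\kappa\wedge L)\,dv'
\]
is nondecreasing on each $I$. So $\E_L(\hat\psi,\psi-\hat\psi)=2\sum_I\int_I(\psi-\hat\psi)h\ge0$. This gives $\E_L(\hat\psi)\le\E_L(\psi)$, and the claim follows as $L\to\infty$.

\emph{Step 2.} Let $f$ be radially nonincreasing with $0\le f\le CVU$. The minimizer of $\E(\psi)-2\int f\psi\,dx$ on $\W_\rad$ is nonnegative. By Lemma \ref{lattice}, there is a minimizing sequence of functions as in Step 1. Since $\int f\hat\psi\ge\int f\psi$, the functions $\hat\psi$ also form a minimizing sequence. Hence the minimizer is nonincreasing.

\emph{Step 3.} Let $\eta$ be Lipschitz and zero near $0$. Let $\phi_\eta\in\W_\rad$ solve $\E(\phi_\eta,\psi)=\int\eta(U)\psi\,d\nu$ for all $\psi\in\W_\rad$. For large $a$, Step 2 applies to $f=(aU^{q-1}\pm\eta(U))|x|^{-\beta}$. So $aU\pm\phi_\eta$ are nonnegative and nonincreasing. This means that $|\phi_\eta|\le aU$ and $|\delta\phi_\eta|\le a|\delta U|$, so $\phi_\eta\in\W_0$.

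If $\psi\in\W_\rad$ is $\E$-orthogonal to $\W_0$, then $\int\eta(U)\psi\,d\nu=0$ for all such $\eta$. By Lemma \ref{strict}, $\psi=0$.
\end{proof}

\section{Nondegeneracy}\label{s3}
This section proves Theorem \ref{thm2}, together with its radial version for every ground state. By Lemmas \ref{embed} and \ref{dense}, the form $\E$ on $\W_\rad$ has discrete spectrum relative to $\langle\cdot,\cdot\rangle$. The first eigenvalue is $1$, with eigenfunction $U$, and the second is at least $\Lambda$.

\subsection{An oscillation lemma for matrices}

\begin{lemma}\label{matrix}
Let $L$ be a real symmetric $N\times N$ matrix with at most one negative eigenvalue. Suppose that $W_{ij}:=-L_{ij}>0$ for $i\ne j$, and that
\begin{equation}\label{kal}
W_{ik}W_{jl}<\min\{W_{ij}W_{kl},\ W_{il}W_{jk}\}\qquad(i<j<k<l).
\end{equation}
If $Lx=0$, then no four entries $x_i,x_j,x_k,x_l$ with $i<j<k<l$ have strictly alternating signs.
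\end{lemma}
\begin{proof}
The statement is invariant under cyclic relabeling and under congruence by positive diagonal matrices. Take a counterexample with $N$ minimal. We use the following elementary fact. For $a,b,w>0$,
\begin{equation}\label{two}
\begin{pmatrix}w-a&-w\\-w&w-b\end{pmatrix}\text{ is negative definite if }w<\frac{ab}{a+b}.
\end{equation}

\emph{Case 1: $N=4$.}
We may assume that $x=(1,-1,1,-1)$ and $\Delta:=W_{14}W_{23}-W_{12}W_{34}\ge0$. Put $\Sigma=W_{12}+W_{23}+W_{34}+W_{14}$. The equation $Lx=0$ determines the diagonal of $L$. Applying \eqref{two} to the index sets $\{1,3\}$ and $\{2,4\}$ gives
\[
\Sigma W_{13}\ge(W_{12}+W_{14})(W_{23}+W_{34}),\qquad\Sigma W_{24}\ge(W_{12}+W_{23})(W_{14}+W_{34}).
\]
The product of the right sides is $(\Sigma W_{12}+\Delta)(\Sigma W_{34}+\Delta)$. So $W_{13}W_{24}\ge W_{12}W_{34}$, contradicting \eqref{kal}.

\smallskip
Now let $N\ge5$. We may assume that $N$ is not one of the four alternating indices, and that $W_{iN}=1$ for all $i<N$. Then \eqref{kal} with $l=N$ gives
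\begin{equation}\label{mono}
W_{ik}<\min\{W_{ij},W_{jk}\}\qquad(i<j<k<N).
\end{equation}
Expanding $(W_{jk}-W_{ik})(W_{jk}-W_{jl})>0$ and using \eqref{kal}, we also get
\begin{equation}\label{add}
W_{ik}+W_{jl}<W_{il}+W_{jk}\qquad(i<j<k<l<N).
\end{equation}

\emph{Case 2: $N\ge5$ and $L_{NN}>0$.}
The Schur complement of $L_{NN}$ has at most one negative eigenvalue, and it annihilates $(x_1,\dots,x_{N-1})$. Its off-diagonal entries are $-(W_{ij}+1/L_{NN})$. They satisfy \eqref{kal}, by \eqref{kal}, \eqref{mono} and \eqref{add} for $W$. This contradicts the minimality of $N$.

\smallskip
\emph{Case 3: $N\ge5$ and $L_{NN}\le0$.}
It suffices to find $\xi$ with
\begin{equation}\label{xi}
\xi_N=0,\qquad\sum_i\xi_i=0,\qquad\xi^TL\xi<0.
\end{equation}
Indeed, then $\xi^TLe_N=0$, and $L$ is negative definite on the span of $\xi$ and $e_N+\eps e_1$ for small $\eps>0$.

Consider the closed walk $\Phi$ on $\R$ with steps $x_1,\dots,x_{N-1}$ and last step $-\sum_{i<N}x_i$. Cut the cycle at a minimum and at a maximum of $\Phi$. The two arcs cannot both be monotone. Replacing $x$ by $-x$ if necessary, assume that the arc from the minimum to the maximum is not monotone. Cut it at two more positions $a$ before $b$, chosen to maximize $\Phi_a-\Phi_b>0$.

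We obtain four consecutive blocks of steps $B_1,\dots,B_4$. Their sums $X_1,\dots,X_4$ alternate strictly in sign and add up to zero. On each block, $\Phi$ stays between its two end values. Label the blocks cyclically so that $N\in B_4$.

There are numbers $c_1,c_2,c_3$, not all equal, such that with $c_4=0$,
\begin{equation}\label{cc}
\sum_\alpha X_\alpha c_\alpha=\sum_\alpha X_\alpha c_\alpha^2=0.
\end{equation}
To see this, assume $X_1>0$; the other sign is symmetric. The form $\sum_{\alpha\le3}X_\alpha c_\alpha^2$ has signature $(2,1)$, and it equals $-X_4>0$ at $(1,1,1)$. So it has a nonzero null vector in the plane $\sum_{\alpha\le3}X_\alpha c_\alpha=0$.

Put $c(i)=c_\alpha$ for $i\in B_\alpha$, and $\xi_i=c(i)x_i$. The first two conditions in \eqref{xi} hold. Since $Lx=0$,
\[
\xi^TL\xi=\sum_{i<j}W_{ij}x_ix_j(c(i)-c(j))^2.
\]
The terms with $j=N$ add up to zero by \eqref{cc}. For an interval $I=[i,j]$ with $1\le i<j<N$, set
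\[
\pi_I=W_{ij}-W_{i-1,j}-W_{i,j+1}+W_{i-1,j+1},
\]
where entries with an index $0$ or $N$ are read as zero. By \eqref{mono} and \eqref{add}, $\pi_I>0$. Since $W_{ij}=\sum_{I\supset[i,j]}\pi_I$, we obtain
\[
\xi^TL\xi=\sum_I\pi_IP_I,\qquad P_I=\sum_{\alpha<\alpha'}Y_\alpha Y_{\alpha'}(c_\alpha-c_{\alpha'})^2,\qquad Y_\alpha=\sum_{i\in I\cap B_\alpha}x_i.
\]
Note that $P_I=(\sum Y_\alpha)(\sum Y_\alpha c_\alpha^2)-(\sum Y_\alpha c_\alpha)^2$.

We claim that $P_I\le0$. If $I$ lies in one block or contains $B_1\cup B_2\cup B_3$, then $P_I=0$. Otherwise $I$ consists of a final piece of one block, at most two whole blocks, and an initial piece of another block. For the two end pieces, $Y_\alpha/X_\alpha\in[0,1]$. Since $P_I$ is affine in each $Y_\alpha$, it is a convex combination of its values on unions of consecutive whole blocks. By \eqref{cc}, these values vanish for zero, one, three or four blocks. For two blocks the value is $X_\alpha X_{\alpha+1}(c_\alpha-c_{\alpha+1})^2\le0$. This proves the claim.

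Finally, $P_I<0$ for $I=B_1\cup B_2$ or for $I=B_2\cup B_3$. So \eqref{xi} holds.
\end{proof}

\subsection{Nondegeneracy in the radial class}
We say that a radial $\phi$ \emph{changes sign at most twice} if, for some $0\le r_1\le r_2\le\infty$, one of $\pm\phi$ is nonpositive on $\{r_1<|x|<r_2\}$ and nonnegative elsewhere. This property is preserved by almost everywhere limits.

\begin{lemma}\label{osc}
Every $\phi\in\NN_\rad$ changes sign at most twice.
\end{lemma}
\begin{proof}
\emph{Step 1: making the eigenvalue simple.}
Let $\phi\ne0$, so that $\Lambda$ is the second eigenvalue. For $\zeta\in C_c^\infty(\{0<r<\rho\})$, extended symmetrically, put $\E_\zeta(\psi)=\iint\zeta\kappa|\delta\psi|^2dx\,dy$.

Every quadratic form on $\NN_\rad$ is the restriction of some $\E_\zeta$. Otherwise there are a basis $(\phi_i)$ and a symmetric matrix $(a_{ij})\ne0$ with $\sum a_{ij}\delta\phi_i\,\delta\phi_j=0$ almost everywhere. Integrate against $f(x)f(y)$, where $f\in C_c$ and $\int f=0$. This gives $\sum a_{ij}(\int f\phi_i)(\int f\phi_j)=0$. The vector $(\int f\phi_i)_i$ is arbitrary, because $\NN_\rad$ contains no nonzero constant. This is a contradiction.

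Choose $\zeta$ so that $\phi$ spans the lowest eigenspace of $\E_\zeta$ on $\NN_\rad$. We apply first-order perturbation theory \cite[Chapter VII, \S4]{Kato} to $\E'=\E+t\E_\zeta$. For small $t>0$, its second eigenvalue is simple, and the corresponding eigenline tends to $\R\phi$ as $t\to0$. Also $k'=(1+t\zeta)k$ still satisfies \eqref{ker}. So it suffices to show that \emph{some} second eigenfunction of $\E'$ changes sign at most twice.

\emph{Step 2: reduction to a ball.}
Restrict $\E'$ to radial functions supported in $B_R$, and replace $V$ by $V\wedge R$. By Lemma \ref{lattice}$(i)$ and the min--max principle, the first two eigenvalues converge to the original ones as $R\to\infty$. By Lemma \ref{embed}, the eigenfunctions converge along a subsequence. So we may fix $R$. The weight is then comparable to $1$ on $B_R$. Call the first two eigenvalues $\lambda_1,\lambda_2$.

\emph{Step 3: discretization.}
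For $0<\tau<1$ and $r<\rho$, let
\[
\kappa_\tau(r,\rho)=(U(r)-U(\rho)+\tau)^{p-2}\,k'(r,\rho+\tau).
\]
As $\tau\downarrow0$, these kernels increase to the kernel of $\E'$. They satisfy \eqref{four}. The bound by $\kappa_{12}\kappa_{34}$ follows from monotonicity. The other bound follows from the last inequality in \eqref{ker}, from $p\le2$, and from
\[
(U_1-U_3+\tau)(U_2-U_4+\tau)-(U_1-U_4+\tau)(U_2-U_3+\tau)=(U_1-U_2)(U_3-U_4)>0,
\]
where $U_i=U(r_i)$.

The form $\E^\tau$ with kernel $\kappa_\tau$ is bounded on $L^2_\rad(B_R)$, and $\E^\tau\le\E'$. Choose a finite partition of $B_R$ into shells $A_i$, so fine that the first two eigenvalues of $\E^\tau$ on step functions are at most $\lambda_1+\tau$ and $\lambda_2+\tau$. Let $\psi_1^\tau,\psi_2^\tau$ be corresponding orthonormal eigenvectors. The mass matrix is diagonal, and the off-diagonal entries of $\E^\tau$ are $-2\iint_{A_i\times A_j}\kappa_\tau$. Integrating \eqref{four} gives \eqref{kal}. By Lemma \ref{matrix}, $\psi_2^\tau$ changes sign at most twice.

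It remains to let $\tau\to0$. Divide $B_R$ into shells $A$ of equal width $h$. For $\tau\le h$, the definition of $k$ gives $\kappa_\tau\ge ch^{-\sigma}/|A|$ on $A\times A$. So each $\psi_i^\tau$ is within $Ch^{\sigma/2}$, in $L^2$, of its averages over these shells. Hence, along a sequence $\tau\to0$, the $\psi_i^\tau$ converge in $L^2$ and almost everywhere to orthonormal functions $\psi_i$. By Fatou's lemma, $\E'(\psi_i)\le\lambda_i$. Thus $\psi_1$ is a first eigenfunction and $\psi_2$ is a second eigenfunction.
\end{proof}

\begin{lemma}\label{bdd}
Every $\phi\in\NN$ satisfies $|\phi|\le C_\phi U$.
\end{lemma}
\begin{proof}
Let $g=\phi/U$. Testing with $(\phi-aU)_+$ and using Lemma \ref{embed}, we get
\[
\|(g-a)_+\|_{L^\gamma(\mu)}^2\le C\int(g-a)_+^2\,d\mu+Ca\int(g-a)_+\,d\mu.
\]
For large $a$, the first term on the right is absorbed. So $y(a)=\int(g-a)_+d\mu$ satisfies $y\le Ca(-y')^{2-2/\gamma}$. Since $2-2/\gamma>1$, the function $y$ vanishes at a finite value of $a$. The same applies to $-\phi$.
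\end{proof}

\begin{lemma}\label{tangent}
Let $(T_h)$ be a nontrivial one-parameter subgroup of $\mathcal G$, with generator $X$. Then $XU\in\W\setminus\{0\}$, $\langle XU,U\rangle=0$, $Q(XU)\le0$ and $\|T_hU-U-hXU\|=o(h)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lin}$(a)$ to $u_j=T_{h_j}U$, where $h_j\downarrow0$. Then $(u_j-U)/\eps_j$ converges weakly in $L^q(\nu)$ to some $\phi\ne0$. On the other hand, $(u_j-U)/h_j\to XU$ in distributions. We have $XU\ne0$, since $T_hU\rightharpoonup0$ as $h\to\infty$. So $XU$ is a nonzero multiple of $\phi$. The last assertion follows from $T_hU-U=\int_0^hT_tXU\,dt$.
\end{proof}

\begin{lemma}\label{radial}
For every normalized ground state, $\NN_\rad=\R Z$.
\end{lemma}
\begin{proof}
Lemmas \ref{dense} and \ref{tangent} give $Z\in\NN_\rad$. Suppose that $\dim\NN_\rad\ge2$. By Lemma \ref{bdd} and \eqref{bounds}, the functional $\int V\phi\,dx$ is finite on $\NN_\rad$. So there is $0\ne\phi\in\NN_\rad$ with
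\begin{equation}\label{orth}
\int V\phi\,dx=\int VU\phi\,dx=0.
\end{equation}
Since $U$ is strictly decreasing, $\phi$ cannot have fewer than two sign changes. By Lemma \ref{osc}, we may assume that $\phi=\phi_1-\phi_2+\phi_3$. Here the $\phi_i\ge0$ are nonzero, and they are supported in $[0,r_1]$, $[r_1,r_2]$ and $[r_2,\infty)$ respectively. They belong to $\W$, since $\phi_2=\phi_-$ and $\phi_1=\chi(U)\phi_+$ for a Lipschitz cutoff $\chi$.

\emph{Step 1: a positive moment.}
Put $W_{ij}=\iint\kappa\,\phi_i(x)\phi_j(y)\,dx\,dy$ for $i\neq j$. Because $Q(\phi,\phi_i)=0$, the matrix of $Q/2$ on the span of $\phi_1,\phi_3$ is the one in \eqref{two}, with $w=W_{13}$, $a=W_{12}$ and $b=W_{23}$. By Lemma \ref{dense} it is not negative definite. Hence
\begin{equation}\label{ww}
\frac{W_{13}}{W_{12}}+\frac{W_{13}}{W_{23}}\ge1.
\end{equation}
For any three radii $\rho_1<\rho_2<\rho_3$, with $U_i=U(\rho_i)$ and $\kappa_{ij}=\kappa(\rho_i,\rho_j)$, we have
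\[
\kappa_{13}U_2^{p-2}<\kappa_{12}U_3^{p-2},\qquad\kappa_{13}U_2^{p-2}<\kappa_{23}U_1^{p-2}.
\]
The first follows from monotonicity. The second follows from \eqref{ker} and $(U_1-U_3)U_2\ge(U_2-U_3)U_1$.

Integrate both against $\phi_1\otimes\phi_2\otimes\phi_3$. With $\alpha_i=\int U^{p-2}\phi_i\,dx$, where $\alpha_3$ may be infinite, this gives $W_{13}\alpha_2<W_{12}\alpha_3$ and $W_{13}\alpha_2<W_{23}\alpha_1$. By \eqref{ww}, $\alpha_1+\alpha_3>\alpha_2$. So there is a Lipschitz cutoff $\chi$ such that $\psi=\chi(U)\phi\in\W$ has compact support and
\begin{equation}\label{mom}
\phi-\psi\ge0,\qquad\int U^{p-2}\psi\,dx>0.
\end{equation}

\emph{Step 2: testing at infinity.}
Let $t>0$ be small. The function $(t-U)_+$ is supported far from the origin, where $\phi\ge0$. By \eqref{orth},
\[
\E(U\wedge t,\phi)=\Lambda\int V(U\wedge t)\phi\,dx=-\Lambda\int V(t-U)_+\phi\,dx\le0.
\]
On the other hand, Lemma \ref{lattice}$(ii)$ gives
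\[
\E(U\wedge t,\phi)\ge\E(U\wedge t,\psi)=2\int(t-U(y))_+\Big(\int\kappa(|x|,|y|)\psi(x)\,dx\Big)dy.
\]
As $|y|\to\infty$, we have $|y|^{n+\sigma}\kappa(|x|,|y|)\to U(x)^{p-2}$ uniformly on the support of $\psi$. By \eqref{mom}, the right side is positive for small $t$. This is a contradiction.
\end{proof}

\subsection{Nonradial perturbations}
\begin{proof}[Proof of Theorem \ref{thm2}]
We prove the statement for every normalized ground state $U\in\M$. By \eqref{second}, $Q\ge0$ on the orthogonal complement of $U$ in $\W$. So $\NN$ contains the listed functions, by Lemma \ref{tangent}.

Let $\psi\in\NN$ be odd under the reflection $y\mapsto\bar y$ in a hyperplane $e^\perp$. For $x,y$ on the same side, $|x-y|<|x-\bar y|$ and $U(y)=U(\bar y)$. Hence replacing $\psi$ by $\operatorname{sgn}(x\cdot e)|\psi|$ strictly lowers $Q$, unless $\psi$ has one sign on each side. Since $Q\ge0$ on odd functions, $\psi$ has one sign on each side. So the odd elements of $\NN$ form a space of dimension at most one.

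If $\beta=0$, this space is $\R\partial_eU$. Let $\phi\in\NN$ be orthogonal to all $\partial_iU$. Then its odd part vanishes for every $e$. So $\phi$ is radial, and Lemma \ref{radial} applies.

If $\beta>0$, we show that the odd space is trivial, and then conclude in the same way. Suppose that $e=e_1$, $\psi\ne0$ and $\psi\ge0$ on $\{x_1>0\}$. For small $\eps>0$, the function $u=U+\eps\psi$ is positive. By \eqref{second}, $[u]^p-S^p\|u\|^p=o(\eps^2)$.

Fix $a>0$ and put $\tilde x=(2a\eps-x_1,x_2,\dots,x_n)$. Let $\tilde u$ be the polarization of $u$ that places the larger of $u(x),u(\tilde x)$ on the side of the origin. The usual two-point inequality gives $[\tilde u]\le[u]$, and
\[
\|\tilde u\|^q-\|u\|^q=\int_{x_1>a\eps}\big(|\tilde x|^{-\beta}-|x|^{-\beta}\big)\big(u(x)^q-u(\tilde x)^q\big)_+dx.
\]
Along a sequence $\eps\to0$, for almost every $x$ with $x_1>0$,
\[
\frac{|\tilde x|^{-\beta}-|x|^{-\beta}}\eps\to\frac{2a\beta x_1}{|x|^{\beta+2}},\qquad\frac{u(x)-u(\tilde x)}\eps\to2\psi(x)+2a\,\partial_1U(x).
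\]
For small $a$, the second limit is positive on a set of positive measure. Fatou's lemma gives $\|\tilde u\|^q\ge\|u\|^q+c\eps^2$. Then $\tilde u$ violates \eqref{ineq}.
\end{proof}

\section{Uniqueness and stability}\label{s4}
The remaining theorems rest on the following consequence of nondegeneracy.

\begin{lemma}\label{coerc}
Let $U$ be a normalized ground state. Suppose either that the $u_j\in D$ are radial and $\OO$ is the set of dilates of $U$, or that $U\in\M$ and $\OO=\mathcal GU$. Assume that
\[
u_j\notin\OO,\qquad\inf_{v\in\OO}\|u_j-v\|\to0,\qquad\limsup[u_j]^p\le M.
\]
Put $d_j=\inf_{v\in\OO}[u_j-v]$. Then neither of the following can hold:
\begin{itemize}
\item[$(a)$] $\|u_j\|^q=M$ and $[u_j]^p\le M+o(d_j^2)$;
\item[$(b)$] $\|H(u_j)\|_{D^*}=o(d_j)$.
\end{itemize}
\end{lemma}
\begin{proof}
As $T$ leaves every compact subset of $\mathcal G$, we have $TU\rightharpoonup0$. So the $L^q(\nu)$ distance from $u_j$ to $\OO$ is attained for large $j$. After applying symmetries, it is attained at $U$.

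Apply Lemma \ref{lin}, noting that $d_j\le C\eps_j$. In either case $\phi_j\to\phi\in\NN\setminus\{0\}$ almost everywhere. By Lemma \ref{radial} or Theorem \ref{thm2}, $\phi=XU$ for a subgroup $(T_h)$ that preserves $\OO$. Lemma \ref{tangent} and the Br\'ezis--Lieb lemma give
\[
\eps_j^{-q}\|u_j-T_{\eps_j}U\|^q=\|\phi_j-\phi\|^q+o(1)=\eps_j^{-q}\|u_j-U\|^q-\|\phi\|^q+o(1).
\]
So $T_{\eps_j}U$ is closer to $u_j$ than $U$ is, a contradiction.
\end{proof}

\subsection{Uniqueness by continuation}
We need two lemmas. The first shows that branches of ground states cannot merge.

\begin{lemma}\label{merge}
Let $U_j,\tilde U_j$ be normalized ground states for $z_j\to z\in\PP$. If both converge almost everywhere to $U$, then $U_j=\tilde U_j$ for large $j$.
\end{lemma}
\begin{proof}
Otherwise, apply Lemma \ref{lin}$(b)$ with $u_j=\tilde U_j$. By Lemmas \ref{dense} and \ref{radial}, $(\tilde U_j-U_j)/\eps_j\to cZ$ with $c\ne0$. Subtract the two normalization conditions and divide by $\eps_j$. By the mean value theorem, \eqref{bounds}, H\"older's inequality and Vitali's theorem,
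\[
\int U^{q-1}(q\log U+1)Z\,d\nu=0.
\]
By the same limiting argument, this integral is the derivative at $h=0$ of $\int(T_hU)^q\log T_hU\,d\nu$, where $T_h$ is the dilation by $e^h$. That derivative equals $(n-\sigma)M/p\ne0$.
\end{proof}

The second lemma shows that branches cannot end.

\begin{lemma}\label{persist}
Let $U$ be a normalized ground state for $z_0$, and let $z_j\to z_0$ in $\PP$. Along a subsequence, $U$ is the almost everywhere limit of normalized ground states for $z_j$.
\end{lemma}
\begin{proof}
Let $X_z$ be the set of nonnegative, radially nonincreasing $u\in D$ with $\|u\|=1$, for the parameters $z$. To each $u\in X_z$ associate the probability density $f_u=u^q|x|^{-\beta}$. Put $u_0=U/\|U\|$ and $E_0=[u_0]^{p_0}$. Let $d(u)$ be the $L^1$ distance from $f_u$ to the set of densities $\lambda^nf_{u_0}(\lambda\,\cdot)$, $\lambda>0$.

\emph{Step 1: loss of mass.}
Let $u_i\in X_{z_i}$ have bounded energy, with $z_i\to z$ and $\limsup d(u_i)\le\theta<1$. We claim that, after dilations and along a subsequence, there are $\tau\in[0,\theta]$ and $u\in X_z$ with
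\begin{equation}\label{loss}
f_{u_i}\to(1-\tau)f_u\ \text{a.e.},\qquad d(u)\le2\theta,\qquad\liminf[u_i]^{p_i}\ge(1-\tau)^{p/q}[u]^p+c\tau^{p/q}.
\end{equation}
Here $c$ is locally uniform in $z$. The first two assertions follow from Helly's theorem and Fatou's lemma.

For the third, write $u_i=a_i+b_i+c_i$ with $a_i=u_i\wedge L^{-1}$ and $c_i=(u_i-L)_+$. The energy of $u_i$ is at least the sum of the three energies. The sets $\{L^{-1}\le u_i\le2L\}$ lie in a fixed ball, so their $f_{u_i}$-mass is at most $1-\tau+o(1)$. Outside them, $u_i^{q_i}\le a_i^{q_i}+(2c_i)^{q_i}$. By \eqref{ineq}, $a_i$ and $c_i$ together have energy at least $c\tau^{p/q}-o(1)$. Applying Fatou's lemma to $b_i$ and letting $L\to\infty$ proves \eqref{loss}.

\emph{Step 2: local minimization.}
Fix $\theta>0$ so small that the following two properties hold. First, $[u]^{p_0}>E_0$ whenever $u\in X_{z_0}$ and $0<d(u)\le2\theta$. This is possible by Lemma \ref{coerc}$(a)$. Second,
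\[
(1-\tau)^{p/q}E+c\tau^{p/q}>E\qquad\text{for }0<\tau\le\theta,\ 0\le E\le E_0+1,\ z\text{ near }z_0.
\]
Define $E(z)=\inf\{[u]^p:u\in X_z,\ d(u)\le\theta\}$. Truncating and mollifying $u_0$ shows that $\limsup_{z\to z_0}E(z)\le E_0$.

Suppose that $z_i\to z_0$, $u_i\in X_{z_i}$, $d(u_i)\le\theta$ and $\limsup[u_i]^{p_i}\le E_0$. Then \eqref{loss} forces $\tau=0$ and $d(u)=0$. Hence $d(u_i)\to0$, by Scheff\'e's lemma.

It follows that, for $z$ near $z_0$, minimizing sequences for $E(z)$ satisfy $\limsup d\le\theta/3$. Apply \eqref{loss} to such a sequence. The limit has $d(u)\le2\theta/3$, so $[u]^p\ge E(z)$, and therefore $\tau=0$. Thus $E(z)$ is attained at some $u_z$ with $d(u_z)<\theta$. Moreover, $d(u_z)\to0$ as $z\to z_0$.

\emph{Step 3: conclusion.}
Let $\zeta\in C_c^\infty$. By (F2), $|u_z+t\zeta|^*-u_z\to0$ in $L^q(dx)\cap L^\infty$, and hence in $L^q(\nu)$. So the rescaled rearrangement is admissible for small $t$. By (F2) again, $t=0$ is a local minimum of $[u_z+t\zeta]/\|u_z+t\zeta\|$. Thus a multiple of $u_z$ is a profile. The functions $u_z+t\eta(u_z)$ are also admissible after rescaling, so \eqref{second} shows that this profile is a ground state.

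Normalize these ground states for $z=z_j$. By Lemma \ref{compact}, a subsequence converges to a normalized ground state $\tilde U$, and $d(\tilde U/\|\tilde U\|)=0$. So $\tilde U$ is a multiple of a dilate of $U$. Both solve the equation and are normalized, so $\tilde U=U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $N(z)$ be the number of normalized ground states. We have $N(z)\ge1$, since extremal functions exist. By Lemmas \ref{compact} and \ref{merge}, $N$ is finite and upper semicontinuous. By Lemma \ref{persist}, it is lower semicontinuous. Since $\PP$ is connected, $N$ is constant, and (F4) gives $N(2,0)=1$. The theorem follows from the observation after Definition \ref{gs} and Lemmas \ref{strict} and \ref{apriori}.
\end{proof}

\subsection{Stability in the functional setting}
We first record the compactness of minimizing sequences.

\begin{lemma}\label{minseq}
If $\|u_j\|=1$ and $[u_j]\to S$, then there are $T_j\in\mathcal G$ such that a subsequence of $T_ju_j$ converges in $D$ to an element of $\M$.
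\end{lemma}
\begin{proof}
Let $f_t=(|u_j|-t/2)_+\wedge(t/2)$ for $t\in2^{\mathbb Z}$. Then
\[
\sum_t\big(t^q\nu(|u_j|\ge t)\big)^{p/q}\le C\sum_t[f_t]^p\le C,\qquad\sum_tt^q\nu(|u_j|\ge t)\ge c.
\]
So one term is bounded below. After a dilation, $\nu(|u_j|\ge1)\ge c$, while $|\{|u_j|\ge1/2\}|\le C$.

If $\beta>0$, a fixed ball therefore meets $\{|u_j|\ge1\}$ in a set of measure at least $c$. If $\beta=0$, the function $f_1$ is bounded in $W^{s,p}(\R^n)$. Summing the Sobolev inequality over unit cubes $B$ gives $c\le\int f_1^q\le C\sup_B\|f_1\|_{L^q(B)}^{q-p}$.

In both cases, after applying symmetries, a subsequence converges almost everywhere to some $u\ne0$. Put $a=\|u\|^q$. The Br\'ezis--Lieb lemma gives
\[
S^p=[u]^p+\lim[u_j-u]^p\ge S^p\big(a^{p/q}+(1-a)^{p/q}\big).
\]
Hence $a=1$, $[u]=S$ and $[u_j-u]\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
If the estimate fails, there are $u_j\notin\M$ with $\|u_j\|^q=M$ and
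\[
\frac{[u_j]}{\|u_j\|}-S\le\frac1j\inf_{v\in\M}\Big(\frac{[u_j-v]}{[u_j]}\Big)^2\le\frac1j.
\]
By Lemma \ref{minseq} and Theorem \ref{thm1}, after changing signs a subsequence approaches $\mathcal GU$. It satisfies $(a)$ in Lemma \ref{coerc}, which is impossible.

To see that the exponent is optimal, take $\phi\in\W_0\setminus\NN$ with $\langle\phi,U\rangle=0$. By \eqref{second}, the deficit of $U+\eps\phi$ is $O(\eps^2)$. Suppose that, along a sequence, $[U+\eps\phi-v_\eps]=o(\eps)$ with $v_\eps\in\M$. Then $\|v_\eps\|=\|U\|+o(\eps)$, so we may take $v_\eps\in\mathcal GU$. Since $(v_\eps-U)/\eps\to\phi$, Lemma \ref{lin}$(a)$ applied to $v_\eps$ gives $\phi\in\NN$, a contradiction. So the distance from $U+\eps\phi$ to $\M$ is at least $c\eps$.
\end{proof}

\subsection{Stability in the critical point setting}
\begin{proof}[Proof of Theorem \ref{thm4}]
If the estimate fails, there are $u_j$ with $0<d_j=\inf_T[u_j-TU]\to0$ and $\|H(u_j)\|_{D^*}=o(d_j)$. This contradicts Lemma \ref{coerc}$(b)$.

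For $u=(1+\eps)U$, the distance to $\mathcal GU$ is $\eps[U]$, and $\|H(u)\|_{D^*}=O(\eps)$. So the rate is optimal.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADG} W. Ao, A. DelaTorre, M. d. M. Gonz\'alez, Symmetry and symmetry breaking for the fractional Caffarelli--Kohn--Nirenberg inequality, \emph{J. Funct. Anal.} 282 (2022).
\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991).
\bibitem{BCM} N. Biswas, S. Chakraborty, D. Mukherjee, Critical fractional $p$-Hardy Sobolev equations: global compactness and multiplicity of positive solutions, arXiv:2609.08510.
\bibitem{BF} L. Brasco, G. Franzina, Convexity properties of Dirichlet integrals and Picone-type inequalities, \emph{Kodai Math. J.} 37 (2014).
\bibitem{BGV} L. Brasco, D. G\'omez-Castro, J. L. V\'azquez, Characterisation of homogeneous fractional Sobolev spaces, \emph{Calc. Var. PDE} 60 (2021).
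\bibitem{BMS} L. Brasco, S. Mosconi, M. Squassina, Optimal decay of extremals for the fractional Sobolev inequality, \emph{Calc. Var. PDE} 55 (2016).
\bibitem{BL} H. Br\'ezis, E. H. Lieb, Sobolev inequalities with remainder terms, \emph{J. Funct. Anal.} 62 (1985).
\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, First order interpolation inequalities with weights, \emph{Compositio Math.} 53 (1984).
\bibitem{CFW} S. Chen, R. L. Frank, T. Weth, Remainder terms in the fractional Sobolev inequality, \emph{Indiana Univ. Math. J.} 62 (2013).
\bibitem{CLO} W. Chen, C. Li, B. Ou, Classification of solutions for an integral equation, \emph{Comm. Pure Appl. Math.} 59 (2006).
\bibitem{CIM} E. B. Curtis, D. Ingerman, J. A. Morrow, Circular planar graphs and resistor networks, \emph{Linear Algebra Appl.} 283 (1998).
\bibitem{DDS} J. D\'avila, M. del Pino, Y. Sire, Nondegeneracy of the bubble in the critical case for nonlocal equations, \emph{Proc. Amer. Math. Soc.} 141 (2013).
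\bibitem{DGK} N. De Nitti, F. Glaudo, T. K\"onig, Non-degeneracy, stability and symmetry for the fractional Caffarelli--Kohn--Nirenberg inequality, arXiv preprint (2024).
\bibitem{DT} S. Deng, X. Tian, Gradient stability of Caffarelli--Kohn--Nirenberg inequality involving weighted $p$-Laplacian, arXiv:2401.04129.
\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence, \emph{Camb. J. Math.} 13 (2025).
\bibitem{FLZ} S. Fan, G.-D. Li, J. Zhang, Symmetry and symmetry breaking for the general-$p$ Caffarelli--Kohn--Nirenberg inequality, arXiv:2611.38792.
\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang, Sharp gradient stability for the Sobolev inequality, \emph{Duke Math. J.} 171 (2022).
\bibitem{FL} R. L. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, \emph{Acta Math.} 210 (2013).
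\bibitem{FLS} R. L. Frank, E. Lenzmann, L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{FS} R. L. Frank, R. Seiringer, Non-linear ground state representations and sharp Hardy inequalities, \emph{J. Funct. Anal.} 255 (2008).
\bibitem{Kal} K. Kalmanson, Edgeconvex circuits and the traveling salesman problem, \emph{Canad. J. Math.} 27 (1975).
\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.
\bibitem{LW} H. Li, J. Wei, Sharp dimensional dependence of the stability constants in the Caffarelli--Kohn--Nirenberg inequality, arXiv:2610.41474.
\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, \emph{J. Eur. Math. Soc.} 6 (2004).
\bibitem{Lieb} E. H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities, \emph{Ann. of Math.} 118 (1983).
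\bibitem{LL} E. H. Lieb, M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.
\bibitem{LZ} G. Liu, Y. R.-Y. Zhang, Sharp stability for critical points of the Sobolev inequality in the absence of bubbling, arXiv preprint (2025).
\bibitem{MM} S. A. Marano, S. Mosconi, Asymptotics for optimizers of the fractional Hardy--Sobolev inequality, \emph{Commun. Contemp. Math.} 21 (2019).
\bibitem{MN} R. Musina, A. I. Nazarov, Complete classification and nondegeneracy of minimizers for the fractional Hardy--Sobolev inequality, and applications, \emph{J. Differential Equations} 280 (2021).
\bibitem{Sal} G. T. Sallee, Stretching chords of space curves, \emph{Geom. Dedicata} 2 (1973).
\bibitem{ZZ} Y. Zhou, W. Zou, The stability on the Caffarelli--Kohn--Nirenberg and Hardy-type inequalities and beyond, arXiv preprint (2023).
\bibitem{ZZ2} Y. Zhou, W. Zou, Gradient stability for the Sobolev inequality with optimal dimensional dependence, arXiv:2611.16946.
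\end{thebibliography}

\end{document}
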